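\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm,centering]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\eorb}{e_{\mathrm{orb}}}
\newcommand{\etop}{e_{\mathrm{top}}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[The algebraic Montgomery--Yang problem]{The algebraic Montgomery--Yang problem:\\ small covers and positive characteristic}
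\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jo, Park and Park proved that a complex rational homology projective plane with quotient singularities and simply-connected smooth locus has at most three singular points. We show that it suffices for the fundamental group of the smooth locus to have no quotient $\Z_2$, $\Z_3$ or $\mathfrak A_5$. None of these three groups can be omitted. We also extend their theorem to tame singularities in characteristics $2$, $3$ and $5$, and in every characteristic $p$ when the surface lifts equisingularly modulo $p^2$. Without tameness it fails for every $p>0$, even for rational surfaces with class group $\Z$. The proof uses twisted $1$-forms in place of gauge theory.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{rational homology projective plane}, or \emph{$\Q$-homology $\PP^2$}, we mean a normal projective surface $S$ with the Betti numbers of $\PP^2$. We write $S^0$ for its smooth locus. Motivated by a question of Montgomery and Yang about circle actions on the $5$-sphere, Koll\'ar \cite[Conjecture 30]{Kol08} predicted the following statement, which is now a theorem of Jo, Park and Park.

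\begin{theorem}[\cite{JPP26}]\label{thm:JPP}
A complex $\Q$-homology $\PP^2$ with quotient singularities and $\pi_1(S^0)=1$ has at most three singular points.
\end{theorem}

Hwang and Keum had settled the cases in which $S$ has a non-cyclic singularity, is not rational, or is a log del Pezzo surface \cite{HK11,HK13,HK14}. The other cases were excluded in \cite{JPP25,JPP26} by invariants of smooth $4$-manifolds, above all Donaldson's diagonalization theorem. A symplectic version of the problem is raised in \cite{JP26}.

For cyclic singularities, the proof of Theorem \ref{thm:JPP} needs only $H_1(S^0;\Z)=0$. In general this weaker hypothesis allows one family of exceptions. For $n$ prime to $30$, let $I_n\subset\mathrm{GL}_2(\C)$ be the icosahedral group of order $120n$. The \emph{Brieskorn quotient} $\PP^2/I_n$ has four singular points, with local groups $\Z_2,\Z_3,\Z_5,I_n$, and its smooth locus has fundamental group $\mathfrak A_5$.

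Our first result allows $H_1(S^0;\Z)$ to be nonzero.

\begin{theorem}\label{thm:C}
Let $S$ be a complex $\Q$-homology $\PP^2$ with quotient singularities and at least four singular points. If the order of $H_1(S^0;\Z)$ is prime to $6$, then $S$ is a Brieskorn quotient.

Consequently, a complex $\Q$-homology $\PP^2$ with quotient singularities has at most three singular points unless $\pi_1(S^0)$ maps onto $\Z_2$, $\Z_3$ or $\mathfrak A_5$.
\end{theorem}

In particular, only covers of $S^0$ of degree at most five matter. The list of three groups is optimal. The quotient of $\PP^2$ by the quaternion group $Q_8\subset\mathrm{SL}_2(\C)$ has singularities $3A_1+D_4$ and $\pi_1(S^0)=\Z_2^2$. The quotient by the projective Heisenberg group has singularities $4A_2$ and $\pi_1(S^0)=\Z_3^2$. The Brieskorn quotients account for $\mathfrak A_5$.

Our proof is algebraic and does not use Theorem \ref{thm:JPP}, so it can also be attempted over an algebraically closed field $\Bbbk$ of characteristic $p>0$. There we use $\ell$-adic Betti numbers and \'etale fundamental groups. A quotient singularity is \emph{tame} if its group has order prime to $p$. A surface $S$ with tame quotient singularities is the coarse space of a smooth Deligne--Mumford stack $\cS$ that agrees with $S$ over $S^0$. We say that $S$ \emph{lifts equisingularly modulo $p^2$} if $\cS$ lifts to $W_2(\Bbbk)$.

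\begin{theorem}\label{thm:p}
Let $S$ be a $\Q$-homology $\PP^2$ in characteristic $p>0$, with tame quotient singularities and simply-connected smooth locus. Then $S$ has at most three singular points in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $p\in\{2,3,5\}$;
\item $S$ lifts equisingularly modulo $p^2$.
\end{enumerate}
In all cases $S$ has at most four singular points. If it has four, three of the local groups are $\Z_2$, $\Z_3$ and $\Z_5$.
\end{theorem}

Neither Donaldson's theorem nor the orbifold Bogomolov--Miyaoka--Yau (BMY) inequality is available here. Log del Pezzo surfaces of rank one can have arbitrarily many singular points if $p=2$ \cite[\S9]{KM99}, and seven if $p=3$ \cite{Ber21}. For $p>5$ they lift to characteristic zero \cite{Lac24}, but that result says nothing about surfaces with ample canonical class.

Tameness cannot be dropped. By a \emph{cyclic} singularity we mean a toric singularity $\A^2/\mu_r$, where $p$ may divide the order $r$.

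\begin{theorem}\label{thm:wild}
For every prime $p$ there is a rational $\Q$-homology $\PP^2$ in characteristic $p$ with $\pi_1(S^0)=1$, $\Cl(S)\cong\Z$, and exactly four singular points. They are cyclic, of orders
\[
p,\qquad p^2+p+1,\qquad 2p^2+p+1,\qquad 2p^2+2p+1 .
\]
A rational $\Q$-homology $\PP^2$ with cyclic singularities, $\pi_1(S^0)=1$ and $\Cl(S)\cong\Z$ has at most four singular points if $p\le5$, and at most five for any $p$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:p} falls short of the bound three for all tame surfaces. We do not know whether a non-liftable surface with four singular points can satisfy its hypotheses when $p\geq7$. By Proposition \ref{prop:BS}, the cotangent bundle of $\cS$ would have to contain an ample line bundle.
\end{remark}

As in \cite{JPP26}, the hard case is that of ample canonical class. It is covered by the following statement, which is the main technical result of this paper.

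\begin{theorem}\label{thm:main}
Let $S$ be a $\Q$-homology $\PP^2$ with tame quotient singularities and ample canonical divisor, such that $\Omega^1_{\cS}$ contains no ample line bundle. Assume either that $\Bbbk=\C$ and $H_1(S^0;\Z)$ has order prime to $6$, or that $p>0$ and $\pi_1(S^0)=1$. Then $S$ has at most three singular points.
\end{theorem}

Here is the idea of the proof. With four singular points, $S^0$ has Euler characteristic $-1$. Riemann--Roch then gives a nonzero $1$-form with values in any line bundle $B$ that is nontrivial at all four points and has larger degree than $K_S$. We choose the local characters of $B$ so that this form must vanish at a singular point. The second Chern class is too small for the zero to be isolated, so the form vanishes along a curve of small degree through that point. Adjunction and Bogomolov's inequality exclude such a curve. A count of quadratic differentials reduces the number of cases far enough that no computer calculation is needed.

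To dispense with liftability, we repeatedly divide by destabilizing foliations. The use of these quotients goes back to Ekedahl \cite{Eke87} and Shepherd-Barron \cite{SB91}. Counting symmetric differentials is an idea of Bogomolov \cite{Bog79}, and the local corrections to $c_2$ follow Miyaoka \cite{Miy84}. The lattice argument of Lemma \ref{lem:lattice} and the congruence modulo $3$ in Section \ref{sec:cyclic} are adapted from \cite{HK11} and \cite[Lemma 5.3]{HK13}.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects facts about class groups, adjunction and Riemann--Roch. Section \ref{sec:descent} treats pencils of rational curves and purely inseparable quotients. Over $\C$, only its first lemma is needed. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, Theorems \ref{thm:C} and \ref{thm:p} in Section \ref{sec:proofs}, and Theorem \ref{thm:wild} in Section \ref{sec:wild}.

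\section{Class groups, adjunction and Riemann--Roch}\label{sec:prelim}

Throughout, $S$ is a $\Q$-homology $\PP^2$ whose singularities are tame quotient singularities or cyclic singularities. If $p=0$, we take $\Bbbk=\C$. The local fundamental group of $x\in S$ is denoted by $G_x$. Its order is prime to $p$; for $\A^2/\mu_r$ it is the prime-to-$p$ part of $\Z_r$. For a constructible set $Z\subset S$, put
\[
\eorb(Z)=\etop(Z)-\sum_{x\in Z}\Bigl(1-\frac1{|G_x|}\Bigr),\qquad e=\eorb(S),\qquad \gamma=\max_x|G_x| .
\]
Universal homeomorphisms preserve these invariants. Intersection numbers on normal surfaces are those of Mumford. Over $\C$ we have $e\ge0$, and $K_S^2\le3e$ if $K_S$ is nef \cite{Miy84,KM99}.

\subsection{The class group}
Let $Y\to S$ be the minimal resolution. Then $b_1(Y)=0$, and $b_2(Y)=\rho(Y)$ exceeds the number of exceptional curves by one. Hence $\Cl(S)=\Z H\oplus T$ with $H$ ample and $T$ finite. The \emph{degree} of a class is its coefficient of $H$. Away from $p$, the group $T$ is dual to $\pi_1(S^0)^{\mathrm{ab}}$.

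Let $\Lambda_i$ be the local class group of the singular point $P_i$. It is the discriminant group of the lattice spanned by the curves over $P_i$, so it carries a nondegenerate $\Q/\Z$-valued form. Away from $p$ it is dual to $G_{P_i}^{\mathrm{ab}}$. A class is \emph{trivial at $P_i$} if its image in $\Lambda_i$ is zero. Let $T_1$ be the image of $T$ in $\Lambda=\bigoplus\Lambda_i$, and put
\[
t=|T_1|,\qquad \Delta=|\Lambda|/t^2 .
\]

\begin{lemma}\label{lem:lattice}
The subgroup $T_1$ is isotropic. Away from $p$, the image of $\Cl(S)$ in $\Lambda$ is $T_1^\perp$, and $T_1^\perp/T_1$ is cyclic. Moreover $H^2=1/\Delta$ up to a power of $p$. If $p=0$ or $S$ is rational, these statements hold without exception at $p$.
\end{lemma}

\begin{proof}
Let $R\subset\operatorname{Num}(Y)$ be spanned by the exceptional curves, and let $\bar R$ be its primitive closure. Then $\Lambda=R^*/R$ and $T_1=\bar R/R$. By Poincar\'e duality, $\operatorname{Num}(Y)$ is unimodular at each prime $\ell\ne p$. It is unimodular at $p$ too if $Y$ is rational. At these primes $\operatorname{Num}(Y)$ maps onto $\bar R^*$ and onto $(R^\perp)^*$, and $\bar R^*/\bar R\cong(R^\perp)^*/R^\perp$. Since $R^\perp$ has rank one, the lemma follows.
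\end{proof}

\begin{lemma}\label{lem:list}
Suppose that $e\ge0$, that $\pi_1(S^0)$ has no quotient $\Z_2$ or $\Z_3$, and that at least four of the groups $G_x$ are nontrivial. Then exactly four are. They are either $\Z_2,\Z_3,\Z_5,I_n$, or cyclic of orders
\begin{equation}\label{eq:list}
\begin{gathered}
(2,3,5,n),\qquad (2,3,7,n)\text{ with }7\le n\le41,\\
(2,3,11,11),\quad(2,3,11,13),\quad(2,5,5,5),\quad(2,5,5,7),\quad(2,5,5,9),
\end{gathered}
\end{equation}
where $n$ is prime to $6$. In particular $e\le7/30$. If $\pi_1(S^0)=1$, the orders of the groups $G_x^{\mathrm{ab}}$ are pairwise coprime.
\end{lemma}

\begin{proof}
The last assertion follows from Lemma \ref{lem:lattice}. The same lemma shows that at most one $|G_x^{\mathrm{ab}}|$ is even and at most one is divisible by $3$. If $|G_x^{\mathrm{ab}}|$ is prime to $6$, then $G_x$ is cyclic or icosahedral \cite[Table 1]{HK11}.

With $\nu$ nontrivial groups, the condition $e\ge0$ reads $\sum1/|G_x|\ge\nu-3$. The left side is at most $\frac12+\frac13+\frac{\nu-2}5$, so $\nu=4$. The group $\Z_2$ occurs because $\frac14+\frac13+\frac25<1$. If $\Z_3$ occurs, the other two reciprocals add up to at least $\frac16$. If it does not, the other three add up to at least $\frac12$. This gives the list.
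\end{proof}

\subsection{Adjunction and instability}
A singularity resolved by a chain of smooth rational curves is \'etale locally toric in every characteristic \cite[\S2]{LN13}. We use two further standard facts.

\smallskip\noindent
\textbf{Adjunction} (\cite[\S3.3 and \S4.1]{Kol13}, \cite{Tan18}). Let $X$ be a normal projective surface, $B$ a reduced divisor, and $C\not\subset B$ an integral curve whose normalization $\tilde C$ has genus $g$. Then
\begin{equation}\label{eq:adj}
(K_X+B+C)\cdot C=2g-2+\sum_{y\in\tilde C}d_y,\qquad d_y\ge0 .
\end{equation}
If $d_y<1$, then the image of $y$ is a point $\A^2/\mu_r$ with $r\ge1$, it lies off $B$, and $C$ is a coordinate axis there. In this case $d_y=1-1/r$.

\smallskip\noindent
\textbf{Bogomolov's inequality} (\cite{Bog79}, \cite[Theorem 3.2]{Lan04}). A rank two bundle $E$ on a smooth projective surface satisfies $c_1^2\le4c_2$ if it is strongly semistable for a nef and big class. Strong semistability means that all Frobenius pullbacks $F^{j*}E$ are semistable; for $p=0$ it means semistability. It is preserved by generically finite pullback, so the inequality also holds on $\cS$. Suppose that $E$ is semistable and that its first unstable pullback is destabilized by a line subsheaf $L$ with quotient class $M$. By Cartier descent, there is then a nonzero map
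\begin{equation}\label{eq:sff}
\OO(L-M)\longrightarrow\Omega^1 .
\end{equation}

\subsection{Riemann--Roch}
Assume now that $S$ is tame. Put $\Omega=\Omega^1_{\cS}$, $K=K_{\cS}$ and $G_i=G_{P_i}$. Then $\operatorname{Pic}\cS=\Cl(S)$ and $c_2(\Omega)=e$. For a vector bundle $E$ on $\cS$,
\begin{equation}\label{eq:RR}
\chi(E)-\chi(\Omega\otimes E)+\chi(K\otimes E)=\etop(S^0)\operatorname{rk}E+\sum_i\dim E_{P_i}^{G_i}.
\end{equation}
This follows from the Riemann--Roch theorem for stacks \cite{Toe99}. The identity contributes $e\cdot\operatorname{rk}E$. For $1\ne g\in G_i$, the factor $\det(1-g)$ cancels and leaves $\operatorname{tr}(g|E_{P_i})/|G_i|$, where the trace is a Brauer trace if $p>0$.

Noether's formula on $Y$ gives
\begin{equation}\label{eq:noether}
K^2=12\chi(\OO_S)-3+\sum_i\lambda(P_i),
\end{equation}
where $\lambda$ depends only on the resolution graph. For the type $\frac1r(1,q)$ we have $\lambda=12s(q,r)-2+2/r$, with $s(q,r)$ the Dedekind sum \cite[\S4]{JPP26}. In particular:
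\[
\begin{array}{c|cccccc}
\text{type}&A_1&\frac13(1,1)&A_2&\frac15(1,1)&\frac15(1,2)&A_4\\[2pt]\hline
\rule{0pt}{11pt}\lambda&-1&-\frac23&-2&\frac45&-\frac85&-4
\end{array}
\]
For $r$ prime to $6$, the integer $12r\,s(q,r)$ satisfies the classical congruences \cite[Chapter 3]{RG72}
\begin{equation}\label{eq:dedekind}
12r\,s(q,r)\equiv0\pmod3,\qquad 12r\,s(q,r)\equiv r-1\pmod4 .
\end{equation}

\section{Rational pencils and purely inseparable quotients}\label{sec:descent}

\subsection{Pencils with at most two punctures}

\begin{lemma}\label{lem:pencil}
Suppose that an open subset of $S$ has a dominant morphism to a curve whose general fibre is irreducible, with normalization $\PP^1$ minus at most two points. Then $e\ge1/\gamma$.

If at most one point is removed, the pencil has a single base point $x_0$, and its members are irreducible. Each member contains at most one point $x\ne x_0$ with $G_x\neq1$, and $|G_x|$ divides the multiplicity of that member. The prime-to-$p$ parts $m_b$ of the multiplicities satisfy $\sum(1-1/m_b)<2$.
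\end{lemma}

\begin{proof}
The base of the pencil is $\PP^1$, since $b_1(Y)=0$. If $p>0$, pull back by a high power of the Frobenius of the base and normalize. This replaces $S$ by a universally homeomorphic surface, and makes the generic fibre a smooth rational curve with separable punctures. Let $V\to\PP^1$ be the normalized graph, $f$ a general fibre, and $D$ the reduced exceptional divisor of $V\to S$. All components of $D$ are horizontal, and $h=D\cdot f\le2$. Any two curves on $S$ meet, so every component of every fibre meets $D$.

Let $C$ be a component of a fibre, of multiplicity $m$. Contract the other components of this fibre. Their images lie on $D$. On the resulting surface,
\[
(K+D+C)\cdot C=(h-2)/m\le0 .
\]
At least one branch of $C$ lies on $D$, and each such branch has $d_y\ge1$. By \eqref{eq:adj}, $C$ is rational, and the $d_y$ off $D$ add up to at most $1-(2-h)/m$. In particular $C$ is unibranch off $D$. Moreover $d_y\ge1-1/|G_x|$ for $y$ over a point $x\notin D$. Thus
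\[
\eorb(C\setminus D)\ge2-\sum d_y\ge0 .
\]

Suppose $h=2$. By this estimate, every fibre of $V\setminus D$ has $\eorb\ge0$. Over the open set where $V$ is a $\PP^1$-bundle and $D$ is \'etale, the Euler characteristic of $V\setminus D$ is nonnegative by the Hurwitz formula. The base points add at least $1/\gamma$.

Suppose $h=1$. Then $D$ is a section lying over one point $x_0$, and $\rho(V)=2$, so the fibres are irreducible. The $d_y$ off $D$ add up to less than $1$. Hence $C\setminus D$ contains at most one singular point $\A^2/\mu_r$, at which $C$ is an axis. As $mC$ is Cartier, $r$ divides $m$. Therefore
\[
e\ge\frac1{|G_{x_0}|}+2-\sum_b\Bigl(1-\frac1{m_b}\Bigr).
\]

It remains to bound the sum. By Abhyankar's lemma, a connected Galois cover of $\PP^1$ with ramification indices $m_b$ pulls back to a cover of $S$ that is \'etale in codimension one. The preimage of the section $D$ is connected, so $G_{x_0}$ maps onto the Galois group. It is thus enough to show that such covers have unbounded degree if $\sum(1-1/m_b)\ge2$.

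For $p=0$ this is classical. For $p>0$, any three indices $r_i\ge2$ prime to $p$ are realized by a Galois cover branched at three given points. If $\pm\frac1{r_1}\pm\frac1{r_2}\pm\frac1{r_3}\in\Z$ for some signs, take a Kummer cover. Otherwise there is a tame rank two hypergeometric $\ell$-adic sheaf with exponent differences $1/r_i$ \cite[Theorem 8.4.2]{Kat90}, and we reduce its projective monodromy modulo a high power of $\ell$. The compositum over all triples has indices $m_b$ and positive genus. It therefore has \'etale covers of arbitrarily large degree, and we take their Galois closures.
\end{proof}

\subsection{Models}
For the rest of this section, $p>0$. For an open set $U\subset S$, let $U^+$ be the union of $U$ and the isolated points of $S\setminus U$. A \emph{model} of $S$ consists of a normal projective surface $X$, a reduced divisor $B$ on it, and a finite surjective purely inseparable morphism $U\to X\setminus B$, where $U\subset S$ is open and
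\begin{equation}\label{eq:model}
U^+=S\qquad\text{or}\qquad\eorb(U^+)\le e-1/\gamma .
\end{equation}
Thus $\eorb(U)\le e$, and $\eorb(U)\le e-1/\gamma$ if $B\ne0$. We use the minimal model program for surfaces \cite{Tan18}.

\begin{lemma}\label{lem:mmp}
A dlt modification of a model is a model. So is the result of a birational step of the $(K_X+B)$-minimal model program on a dlt model.
\end{lemma}

\begin{proof}
A dlt modification removes finitely many points from $U$ and does not change $U^+$. Now let $C$ be a contracted curve, so that $(K_X+B)\cdot C<0$ and $C^2<0$.

If $C\subset B$, then $U$ is unchanged unless $C$ is a connected component of $B$. The connected components of $B$ correspond to those of $S\setminus U$. Every curve on $S$ is ample, so a negative definite component corresponds to an isolated point. Contracting it adds this point to $U$ and leaves $U^+$ unchanged.

If $C\not\subset B$, then $C$ meets $B$, since a complete curve in $U$ has positive square. By \eqref{eq:adj}, $C\setminus B$ is an affine line through at most one singular point. Hence removing $C$ lowers $\eorb(U^+)$ by at least $1/\gamma$.
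\end{proof}

Let $(X,B)$ be a dlt model. A singular point $x\notin B$ is klt, so its resolution graph is a chain or a fork. This is the graph of a complex quotient singularity, and we let $o(x)$ be the order of the corresponding group. The prime-to-$p$ local fundamental group has Mumford's presentation \cite{CS93}, so $|G_x|$ divides $o(x)$. Put
\begin{equation}\label{eq:eps}
\varepsilon(X,B)=\etop(X^0\setminus B)+\sum_{x}\frac1{o(x)}
=\eorb(U)-\sum_x\Bigl(\frac1{|G_x|}-\frac1{o(x)}\Bigr)\le e,
\end{equation}
where $x$ runs over $\Sing X\setminus B$.

\begin{lemma}\label{lem:c2}
Let $c=K_X+B$, let $\Theta$ be ample, and let $E=\Omega^1_{X^0}(\log B)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $E$ is strongly $\Theta$-semistable, then $c^2\le4\varepsilon(X,B)$.
\item If $F^{j*}E$ has a saturated line subsheaf of class $p^jL$, then $L\cdot(c-L)\le\varepsilon(X,B)$.
\end{enumerate}
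\end{lemma}

\begin{proof}
On the minimal resolution $\tilde X$, let $D$ be the sum of $B$ and all exceptional curves. Then $c_2(\Omega^1_{\tilde X}(\log D))=\etop(X^0\setminus B)$. Let $X^\natural\to X$ extract the central curve $C_x$ of each fork, and put $B^\natural=B+\sum C_x$. The map $\tilde X\to X^\natural$ contracts only chains.

\'Etale locally on $X^\natural$, each chain is toric. Let $Z_1,Z_2$ be the two disjoint noncompact toric curves at its ends. The bundle of forms with logarithmic poles along all toric curves is trivial. The residues along $Z_1$ and $Z_2$ are given by the corresponding rays modulo $p$. Taking the kernel of the residues along those $Z_i$ that are not in $D$, we obtain the following local descriptions of $\Omega^1_{\tilde X}(\log D)$:
\begin{itemize}
\item $\OO\oplus\OO(-Z_1)$ at a point of $B^\natural$, where $Z_2\subset D$;
\item $\OO\oplus\OO(-Z_1-Z_2)$ at a point off $B^\natural$ whose order is divisible by $p$;
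\item $\OO(-Z_1)\oplus\OO(-Z_2)$ at a point off $B^\natural$ whose order $r$ is prime to $p$.
\end{itemize}
In particular, the reflexive hull of $\Omega^1_{X^\natural}(\log B^\natural)$ is locally a sum of two $\Q$-Cartier divisorial sheaves. Its reflexive pullback to a suitable finite cover is locally free. Let $\mathcal E$ be the resulting bundle on a resolution $W$ of that cover. We divide all intersection numbers on $W$ by the degree of $W\to X$.

To pass from $\Omega^1_{\tilde X}(\log D)$ to $\mathcal E$, one replaces each local summand by the $\Q$-divisor that is numerically trivial on the chain. In the first two cases this does not change $c_2$. In the third it adds $1/r$, the local intersection number of the two axes on $X^\natural$.

We have $c_1(\mathcal E)=c+N$, where $N=\sum a_xC_x$. For a fork with arms of orders $r_1,r_2,r_3$, adjunction and the usual formula for the order of the group give
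\[
(a_xC_x)^2=\frac{(1/r_1+1/r_2+1/r_3-1)^2}{C_x^2}=-\frac4{o(x)} .
\]
Twisting $\mathcal E$ formally by $-N/2$ changes $c_2$ by $-N^2/4$. The twisted bundle therefore has $c_1=c$ and $c_2\le\varepsilon(X,B)$. Bogomolov's inequality on $W$ gives (a).

In (b), the saturated subsheaf on $W$ has twisted class $p^j(L+Z)$, where $Z$ is exceptional over $X$. Hence $c_2\ge(L+Z)\cdot(c-L-Z)\ge L\cdot(c-L)$.
\end{proof}

\subsection{Descent}
Call a dlt model \emph{final} if $K_X+B$ is nef, or if $\rho(X)=1$ and $-(K_X+B)$ is ample. For instance, $(S,0)$ is final.

\begin{proposition}\label{prop:descent}
Let $\eta>0$. Suppose that every final model, with $c=K_X+B$, satisfies one of the following conditions:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\varepsilon(X,B)\le-\eta$;
\item $\rho(X)=1$, and $\Omega^1_{X^0}(\log B)$ has a saturated ample line subsheaf $L$ with $L\cdot(c-L)\le-\eta$.
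\end{enumerate}
Then $e\ge1/\gamma$.
\end{proposition}

\begin{proof}
We shall produce a pencil as in Lemma \ref{lem:pencil}.

\emph{Step 1: a foliation.} Let $(X,B)$ be final. Choose an ample class $\Theta$, scaled so that $\Theta^2=1$, for which $y=c\cdot\Theta$ satisfies $y^2\le c^2+\eta/4$. If $\rho(X)=1$ or $c\equiv0$, any ample class works. Otherwise take a multiple of a small ample perturbation of $c$.

In case (i), Lemma \ref{lem:c2}(a) shows that some $F^{j*}E$ is unstable. Take $j$ minimal, and let $p^jL$ be the destabilizing class. In case (ii), take the given $L$ and $j=0$. Put $M=c-L$ and $x=-M\cdot\Theta$. In both cases $L\cdot M\le-\eta$ and $(L-M)\cdot\Theta=y+2x>0$. The Hodge index theorem gives $(y+2x)^2\ge(L-M)^2\ge c^2+4\eta$, so
\begin{equation}\label{eq:xy}
x(x+y)\ge\tfrac{15}{16}\eta,\qquad x>0,\qquad x+y>0 .
\end{equation}
If $j\ge1$, then $E$ is semistable, and \eqref{eq:sff} gives $p^j(y+2x)\le y/2$. This is impossible because $y+2x>|y|$. Thus $L\subset E$, and its annihilator is a foliation $\mathcal F\subset T_X(-\log B)$ of class $-M$. Its $p$-curvature is a section of $pM-L$. This class has negative $\Theta$-degree, so $\mathcal F$ is $p$-closed.

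\emph{Step 2: the quotient.} Let $\pi\colon X\to X'=X/\mathcal F$, and let $B'$ be the reduced image of $B$. Then $(X',B')$ is a model. A component of $B'$ pulls back with multiplicity $1$ or $p$, according as its preimage is tangent to $\mathcal F$ or not. The canonical bundle formula \cite{Eke87} therefore gives $\pi^*(K_{X'}+B')=c+(p-1)M$. Define $\Theta'$ by $\pi^*\Theta'=\sqrt p\,\Theta$. Then $\Theta'^2=1$ and
\[
y':=(K_{X'}+B')\cdot\Theta'=\frac{y-(p-1)x}{\sqrt p}.
\]
Take a dlt modification of $(X',B')$ and run the minimal model program. By Lemma \ref{lem:mmp}, it ends with a model $(X'',B'')$. If this is a Mori fibre space over a curve, the general fibre is $\PP^1$ and meets $B''$ at most once, and we have the desired pencil. Otherwise $(X'',B'')$ is final, and we repeat the construction. Put $c''=K_{X''}+B''$.

\emph{Step 3: the change in volume.} Suppose that $c$ and $c''$ are nef. On the dlt modification, the log canonical class is the pullback of $c''$ plus an effective divisor. The Hodge index theorem gives $0\le\sqrt{c''^2}\le y'$. Hence $x\le y$, and $xy\ge\frac{15}{32}\eta$ by \eqref{eq:xy}. It follows that
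\[
c''^2\le(y-x)^2\le y^2-xy\le c^2-\eta/5 .
\]
After finitely many rounds we therefore reach a model with $\rho(X)=1$ and $-c$ ample.

For such a model, $x>-y>0$, so $y'<\sqrt p\,y<0$. Thus $-(K_{X'}+B')$ is numerically ample, of square at least $pc^2$. On the dlt modification, the anti-log-canonical class is its pullback plus an effective divisor. Hence $-c''$ is ample. Birational pushforward does not decrease squares, so $c''^2\ge pc^2$. We may therefore assume that $-c$ is ample and $c^2>48$.

\emph{Step 4: the pencil.} Apply bend and break \cite[Theorem II.5.8]{Kol96} to a general very ample curve. Through each of its points we obtain a rational curve $f$ with $-c\cdot f\le4$. Then $f^2\le16/c^2<1/3$. The group $\Cl(X)$ is finitely generated of rank one, since the Albanese dimension is invariant under purely inseparable extensions. So infinitely many of these curves lie in one linear system $|f|$. As $f^2<1$, an integral member meets no other member at a smooth point of $X$. Hence $|f|$ is a pencil with integral rational general member.

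We have $(K_X+B+f)\cdot f<0$, so $\sum d_y<2$ in \eqref{eq:adj}. A branch on $B$ has $d_y\ge1$. A branch through a base point has either $d_y\ge1$, or $d_y=1-1/r$ with $1/r\le f^2<1/3$. So there are at most two branches of these two kinds. Removing $B$ and the base points and pulling back to $U$, we can apply Lemma \ref{lem:pencil}.
\end{proof}

\begin{corollary}\label{cor:e}
We have $e\ge0$.
\end{corollary}

\begin{proof}
Otherwise condition (i) holds with $\eta=-e$, by \eqref{eq:eps}, and Proposition \ref{prop:descent} gives $e>0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Suppose that $S$ satisfies the hypotheses of Theorem \ref{thm:main} and has at least four singular points. Since $e\ge0$, Lemma \ref{lem:list} applies. We number the points $P_1,\dots,P_4$ in the order used there. In particular $p=0$ or $p\ge5$, the order of $T$ is prime to $6$, and $\etop(S^0)=-1$. A class is trivial at the $A_1$ point $P_1$ exactly when its degree is even. Thus $k=\deg K$ is even.

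\subsection{Setup and basic inequalities}
The first lemma does not use the ampleness of $K$.

\begin{lemma}\label{lem:vanish}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every line subsheaf of $\Omega$ has negative degree.
\item $H^1(\cS,-A)=0$ for every ample $A$, and semistable rank two bundles on $\cS$ are strongly semistable.
\item $H^1(\OO_S)=0$. If $p>0$, then $T=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A subsheaf $L$ of degree zero is saturated and trivial at $P_1$. The corresponding section of $\Omega(-L)$ vanishes at $P_1$. Hence $e\ge1/2$, which is false.

(b) For $p=0$ this is Kawamata--Viehweg vanishing. For $p>0$, the kernel of the Frobenius map $H^1(-A)\to H^1(-pA)$ embeds in $H^0(\Omega(-pA))=0$, and $H^1(-p^jA)=0$ for large $j$. The second assertion follows from \eqref{eq:sff}.

(c) For $p=0$, use $b_1=0$. Let $p>0$. As $H^0(\Omega)=0$, Frobenius is injective on $H^1(\OO_S)$. It has no nonzero fixed vector, because there are no \'etale $\Z_p$-covers. So $H^1(\OO_S)=0$. The $p$-torsion of $\operatorname{Pic}\cS$ embeds in $H^0(\Omega)$, and any other torsion would give an \'etale cover of $S^0$.
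\end{proof}

\begin{lemma}\label{lem:gor}
We have $K^2\le4e$, $\chi(\OO_S)=1$ and $H^2=1/\Delta$. At least two of the singular points are Gorenstein.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:vanish}, $\Omega$ is stable and strongly semistable, so $K^2\le4e<1$. Hence $K$ is not Cartier, and the number $g$ of Gorenstein points is at most three. Write $\chi=\chi(\OO_S)\ge1$. Formula \eqref{eq:RR} for $E=\OO,K,\Omega$ gives
\begin{equation}\label{eq:chis}
\begin{gathered}
\chi(\Omega)=2\chi-3,\qquad\chi(\Omega(K))=\chi+h^0(2K)+1-g,\\
\chi(\Omega\otimes\Omega)=\chi(\Omega)+\chi(\Omega(K))+2 .
\end{gathered}
\end{equation}
The space $H^2(\Sym^2\Omega)$ is dual to the space of trace-free endomorphisms of $\Omega$, which is zero by stability. Since $\Omega\otimes\Omega=\Sym^2\Omega\oplus K$, we get
\[
h^0(\Sym^2\Omega)\ge h^0(2K)+2\chi-g .
\]
The discriminant is a homogeneous quadratic map $H^0(\Sym^2\Omega)\to H^0(2K)$. A nonzero section with zero discriminant would be a section of $L^{\otimes2}$ for a line subsheaf $L\subset\Omega$, contrary to Lemma \ref{lem:vanish}(a). A homogeneous map without nontrivial zeros cannot lower dimension. So $g\ge2\chi$, which gives $\chi=1$ and $g\ge2$.

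By Lemma \ref{lem:lattice}, it remains to show that $H^2$ is a $p$-adic unit if $p>0$. We now know that $H^0(\Omega)=H^2(\Omega)=H^0(K)=0$. Thus $H^1(\Omega)$ is a line, and its cup product is nondegenerate by Serre duality. Let $Z^1\subset\Omega$ be the sheaf of closed forms. The Cartier sequence $0\to\OO^*/\OO^{*p}\to Z^1\to\Omega\to0$ and the inclusion $\Omega/Z^1\subset K$ give injections
\[
\operatorname{Pic}(\cS)/p\hookrightarrow H^1(Z^1)\hookrightarrow H^1(\Omega).
\]
So the class of $H$ in $H^1(\Omega)$ is nonzero, and $H^2\not\equiv0\pmod p$.
\end{proof}

\begin{lemma}\label{lem:form}
If $B-K$ is ample and $B$ is nontrivial at all four points, then $H^0(\Omega(B))\ne0$.
\end{lemma}

\begin{proof}
By \eqref{eq:RR} and Lemma \ref{lem:vanish}(b), $\chi(\Omega(B))=h^0(B)+h^0(B+K)+1$. Also $h^2(\Omega(B))=h^0(\Omega(-B))=0$.
\end{proof}

Given a nonzero section of $\Omega(B)$, let $\Gamma$ be its divisor of zeros and put $N=B-\Gamma$. Dividing by the equation of $\Gamma$ gives $\omega\in H^0(\Omega(N))$ with isolated zeros. By Lemma \ref{lem:vanish}(a), $\deg N>0$. Let $z_x$ be the length of the zero scheme of $\omega$ on the smooth chart at $x$. Then
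\begin{equation}\label{eq:zeros}
\sum_x\frac{z_x}{|G_x|}=e+N\cdot(N+K)\le e+B\cdot(B+K),\qquad\deg\Gamma<\deg B .
\end{equation}

Next let $C\subset S$ be an integral curve of geometric genus $g(C)$, with $b_x$ branches at $x$. Suppose that its preimage on the smooth chart at $x$ has $r_x$ branches and delta invariant $\delta_x$. Put $\mu_x=2\delta_x-r_x+1\ge0$. Adjunction on $\cS$ reads
\begin{equation}\label{eq:orbadj}
(K+C)\cdot C=2g(C)-2+\sum_{x\in C}\Bigl(b_x+\frac{\mu_x-1}{|G_x|}\Bigr).
\end{equation}

\begin{lemma}\label{lem:curve}
Suppose that $C$ contains exactly two singular points $P_i,P_j$ of $S$, and put $\sigma=1/|G_i|+1/|G_j|$. If $(K+C)\cdot C<1-\sigma$, then
\[
\sigma\le2e+C\cdot(C-K).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:orbadj}, $C$ is rational, unibranch at $P_i$ and $P_j$, and smooth elsewhere. With $\delta=\sum\delta_x/|G_x|$, the same formula gives $(K+C)\cdot C\le2\delta-\sigma$. So it suffices to prove $\delta\le e+C^2$.

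Let $V$ be the dual of the kernel of $T_{\cS}\to\OO_C(C)$. It is a rank two bundle contained in $\Omega(C)$. The cokernel of this map has degree at least $\delta$, because the Jacobian ideal of a plane curve lies in its conductor. Hence
\[
c_1(V)=K+C,\qquad c_2(V)\le e+(K+C)\cdot C-\delta .
\]
If $V$ is semistable, then $c_2(V)\ge(K+C)^2/4\ge K\cdot C$. Otherwise it has a saturated line subsheaf $A$ with $\deg A>\frac12\deg(K+C)$. Lemma \ref{lem:vanish}(a) gives $\deg A<\deg C$, so $c_2(V)\ge A\cdot(K+C-A)\ge K\cdot C$. In both cases $\delta\le e+C^2$.
\end{proof}

\subsection{The icosahedral case}
Suppose $G_4=I_n$, so that $|\Lambda|=30n$. The even integer $\kappa=tk$ satisfies
\[
0<\kappa^2=30nK^2\le120ne=4n+1 .
\]
The complex surface $\PP^2/I_n$ has $K^2=(n+1)^2/30n$. Its resolution graphs can differ from those of $S$ only at the points of orders $3$ and $5$. By \eqref{eq:noether},
\[
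\kappa^2=(n+1)^2-\theta n=1+n(n+2-\theta),\qquad\theta\in\{0,\pm40\}+\{0,\pm72,\pm144\}.
\]
The odd number $n+2-\theta$ must be $1$ or $3$. In particular $\theta\ge0$, so
\[
\theta\in\{0,32,40,72,104,112,144,184\}.
\]

If $n+2-\theta=1$, then $\kappa^2=\theta$. So $\theta=144$, $n=143$, $t=1$ and $k=12$. But $\theta=144$ forces $P_3$ to be of type $A_4$, and then $5$ divides $k$. This is a contradiction.

If $n+2-\theta=3$, then $\kappa^2=3\theta+4$, so $\theta=0$ or $32$. As $n=\theta+1$ is prime to $30$, we get $n=1$ and $k=2$. By \eqref{eq:noether}, the singularities are $A_1$, $\frac13(1,1)$, $\frac15(1,1)$ and $E_8$. Thus $K_Y^2=-2$. If $D\subset Y$ is the $(-5)$-curve, Riemann--Roch gives $h^0(2K)\ge h^0(2K_Y+D)\ge1$.

By \eqref{eq:chis}, $\Omega(K)$ has a nonzero section. For $B=K$, the bound in \eqref{eq:zeros} is $37/120<1/3$. So $\omega$ vanishes at neither $P_1$ nor $P_2$. At $P_1$ this makes $\deg N$ odd, hence equal to $1$. At $P_2$ both coordinates have the same local class as $K$, so $\deg N\equiv2\pmod3$. This contradiction excludes the icosahedral case.

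\subsection{Reduction of the cyclic case}\label{sec:cyclic}
The orders $r_1,\dots,r_4$ are now as in \eqref{eq:list}. If $t>1$, then $p=0$, and the BMY inequality gives $k^2\le3e|\Lambda|/t^2$. Outside the family $(2,3,5,n)$, we have $e|\Lambda|\le25$ and $t\ge5$, except for $(2,3,7,7)$, where $e|\Lambda|=35$ and $t=7$. In each case $k^2<4$, which is impossible. So $t=1$ outside that family.

When $t=1$, the orders are pairwise coprime and $H$ generates each $\Lambda_i$. Let $x_iH$ and $y_iH$ be the local classes of the two coordinate axes at $P_i$. Their sum is $-K$, and they meet with multiplicity $1/r_i$. Modulo $\Z$, a global intersection number is the sum of the local ones at the singular points. Therefore
\begin{equation}\label{eq:cong}
x_i+y_i\equiv-k,\qquad x_iy_i\equiv\Delta/r_i\pmod{r_i}.
\end{equation}
In particular $k^2-4\Delta/r_i$ is a square modulo $r_i$. At the point of order $3$, these congruences hold for every $t$.

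\smallskip
\emph{Suppose that $P_2$ is of type $A_2$.} Then $3\mid k$, so $K^2=k^2/\Delta\equiv0\pmod3$. By \eqref{eq:noether} and \eqref{eq:dedekind},
\[
(-2+2/r_3)+(-2+2/r_4)\equiv0\pmod3 ,
\]
which forces $r_3\equiv r_4\equiv1\pmod3$. The orders are thus $(2,3,7,n)$, and $t=1$. From $k^2\le4(42-n)$ we get $k=6$ and $n\in\{13,19,25,31\}$. Among these, $k^2-168=-132$ is a square modulo $n$ only for $n=19$. Then $\Delta=798$ and $e=23/798$, and \eqref{eq:cong} gives $x_3\equiv y_3\equiv4\pmod7$.

Apply Lemma \ref{lem:form} to $B=13H$. The bound in \eqref{eq:zeros} is $270/798$. If $\Gamma$ missed $P_3$, both coefficients of $\omega$ would have local class $13-4\equiv4\cdot4\pmod 7$. They would vanish to order at least four, which would give $z_{P_3}\ge16$. So $\Gamma$ has a component $C$ through $P_3$, of degree $d\le12$. It contains $P_4$ because $19\nmid d$. Since
\[
(K+C)\cdot C\le\tfrac{216}{798}<\tfrac{243}{798}=-2+\tfrac12+\tfrac67+\tfrac{18}{19},
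\]
it contains neither $P_1$ nor $P_2$. Lemma \ref{lem:curve} gives $156\le46+d(d-6)\le118$, a contradiction.

\smallskip
So $P_2$ has type $\frac13(1,1)$, and $3\nmid k$. By Lemma \ref{lem:gor}, $P_3$ or $P_4$ is Gorenstein. Outside the family $(2,3,5,n)$, this gives $k\ge14$, whereas $k^2\le4e\Delta\le124$. Within that family, if $P_4$ is Gorenstein and $n\ge7$, then \eqref{eq:noether} makes $K^2$ negative or equal to $32/15$. Both are impossible. After exchanging $P_3$ and $P_4$ if necessary when $n=5$, we are left with the types
\begin{equation}\label{eq:remaining}
A_1,\qquad\tfrac13(1,1),\qquad A_4,\qquad\tfrac1n(1,q).
\end{equation}

\subsection{The remaining case}
For the types \eqref{eq:remaining} we have $e=\frac1{30}+\frac1n$ and $\Delta=30n/t^2$. Formula \eqref{eq:noether} becomes $k^2t^2/10=3nK^2=4n+36n\,s(q,n)+6$. By \eqref{eq:dedekind},
\begin{equation}\label{eq:parity}
n\equiv3-k^2/2\pmod4 .
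\end{equation}
The two axes at $P_3$ have opposite classes $\pm\xi\in\Lambda_3$. Call a class $B$ \emph{admissible} if it satisfies the hypotheses of Lemma \ref{lem:form} and has local class $\pm2\xi$ at $P_3$.

\begin{lemma}\label{lem:key}
If there is an admissible class of degree $m$, then at least one of the following holds:
\begin{align}
m(m+k)&\ge\Delta\bigl(\tfrac{11}{30}-\tfrac1n\bigr),\label{eq:alt1}\\
(m-1)(m-1-k)&\ge\Delta\bigl(\tfrac2{15}-\tfrac1n\bigr).\label{eq:alt2}
\end{align}
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:alt1} fails. Then the bound in \eqref{eq:zeros} is less than $2/5$, and
\begin{equation}\label{eq:small}
(K+\Gamma)\cdot\Gamma<\tfrac{11}{30}-\tfrac1n .
\end{equation}
The form $\omega$ does not vanish at $P_1$. So $\deg N$ is odd, and $\Gamma$ is trivial at $P_1$.

Suppose that $\Gamma$ misses $P_3$. Up to a common sign, the two coefficients of $\omega$ then have local classes $\xi$ and $3\xi$. They vanish to orders at least one and two, so $z_{P_3}\ge2$. This contradicts the bound $2/5$. Hence $\Gamma$ has a component $C$ through $P_3$. We determine the other singular points on $C$, using \eqref{eq:small} each time.

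If $P_4\notin C$, then $K\cdot C\in\frac13\Z$ and $C^2\in\frac1{30}\Z$, so $(K+C)\cdot C\ge\frac{11}{30}$. Thus $P_4\in C$.

If $P_2\in C$, then \eqref{eq:orbadj} gives $(K+C)\cdot C\ge\frac7{15}-\frac1n$. Thus $P_2\notin C$.

If $P_1\in C$, then $(K+C)\cdot C\ge\frac3{10}-\frac1n+\frac12\mu_{P_1}$. So $\mu_{P_1}=0$, and $C$ is nontrivial at $P_1$. Hence $\Gamma-C$ has a component $C'$ through $P_1$. If $C'\ne C$, then $\Gamma^2\ge2C\cdot C'\ge1$. If $C'=C$, then $(K+\Gamma)\cdot\Gamma\ge\frac35-\frac2n$. As $n\ge5$, both contradict \eqref{eq:small}. Thus $P_1\notin C$.

Lemma \ref{lem:curve} now gives $C\cdot(C-K)\ge\frac2{15}-\frac1n$. Since $\deg C\le m-1$ and $k\le m-1$, this implies \eqref{eq:alt2}.
\end{proof}

If $T$ is trivial at $P_3$, then $H$ generates $\Lambda_3$ and $10\mid k$. In this situation we put
\begin{equation}\label{eq:m}
m=\begin{cases}
k+3&\text{if }\xi=\pm H,\\
k+1&\text{if }\xi=\pm2H\text{ and }k\equiv1\pmod3,\\
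k+9&\text{if }\xi=\pm2H\text{ and }k\equiv2\pmod3 .
\end{cases}
\end{equation}
Every class of degree $m$ is nontrivial at $P_1$ and $P_2$, and equals $\pm2\xi$ at $P_3$.

\smallskip
\textbf{Case 1: $t=1$.} Here $\Delta=30n$ and $n\ge k^2/4-30$. By \eqref{eq:cong} at $P_2$ and $P_3$, we have $n\equiv19\pmod{30}$ if $\xi=\pm H$, and $n\equiv1\pmod{30}$ otherwise. If $n=19$, then $k=10$ and $m=13$. If $n\ge31$, then $m\le2\sqrt{n+30}+9<n$. So $mH$ is admissible.

The right side of \eqref{eq:alt2} is $4n-30\ge\max\{46,k^2-150\}$. The left side is at most $24$ for $k=10$, and at most $8(k+8)$ for $k\ge20$. So \eqref{eq:alt2} fails, and \eqref{eq:alt1} gives
\[
m(m+k)\ge11n-30\ge\tfrac{11}4k^2-360 .
\]
This excludes $k\ge50$, since $m\le k+9$. It also excludes $k=40$, where $m\le43$. For $k=10$ and $k=20$ it leaves
\[
(k,n)=(10,19),\quad(20,79),\quad(20,91),\quad(20,121).
\]
The first and last pairs violate \eqref{eq:parity}. The other two violate \eqref{eq:cong}, since $k^2-120=280$ is not a square modulo $79$ or modulo $13$.

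\smallskip
In the two remaining cases $t\ge5$ and $p=0$. Then $\Delta/n\le6/5$, and the BMY inequality gives $\Delta\ge10k^2-36$. Lemma \ref{lem:key} says that an admissible class of degree $m$ satisfies
\begin{equation}\label{eq:tors}
\begin{aligned}
m(m+k)&\ge\tfrac{11}{30}\Delta-\tfrac65\ge\tfrac{11}3k^2-\tfrac{72}5,\qquad\text{or}\\
(m-1)(m-1-k)&\ge\tfrac2{15}\Delta-\tfrac65\ge\tfrac43k^2-6 .
\end{aligned}
\end{equation}

\smallskip
\textbf{Case 2: $t>1$ and $T$ is trivial at $P_3$.} Then $T$ is nontrivial at $P_4$. Adding a torsion class if necessary, we find an admissible class of the degree \eqref{eq:m}. Both alternatives in \eqref{eq:tors} fail for $k=10$ and $m\le13$. They also fail for $k\ge20$ and $m\le k+9$.

\smallskip
\textbf{Case 3: $T$ maps onto $\Lambda_3$.} The group $T_1\subset\Lambda_3\oplus\Lambda_4$ is isotropic, so it meets $\Lambda_3$ trivially and embeds in $\Lambda_4$. Put $m=k+1$ if $k\equiv1\pmod3$, and $m=k+3$ otherwise. There are classes of degree $m$ with local classes $2\xi$ and $-2\xi$ at $P_3$. They differ at $P_4$, so one of them is admissible.

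Write $\Delta=6n_0$, where $n_0=5n/t^2$ is an integer prime to $6$. For $k\ge8$, both alternatives in \eqref{eq:tors} fail. For $k=4$ we have $m=5$ and obtain $124\le\Delta\le126$. This gives $n_0=21$, which is not prime to $6$.

For $k=2$ we have $m=5$ and obtain $n_0\le16$. By \eqref{eq:cong} at $P_2$, $n_0\equiv2\pmod3$. By \eqref{eq:parity}, $n_0\equiv n\equiv1\pmod4$. So $n_0=5$ and $n=t^2$. The image of $T_1$ in $\Lambda_4\cong\Z_{t^2}$ has order $t$, and is therefore isotropic. As $T_1$ is isotropic, its image $\Lambda_3$ is isotropic as well. This contradicts the nondegeneracy of the form on $\Lambda_3$, and Theorem \ref{thm:main} is proved. \qed

\section{Proofs of Theorems \ref{thm:C} and \ref{thm:p}}\label{sec:proofs}

\subsection{The complex case}
We use the following theorem of Hwang and Keum \cite{HK11}: a complex $\Q$-homology $\PP^2$ with four quotient singularities, not all cyclic, and $H_1(S^0;\Z)=0$ is a Brieskorn quotient.

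\begin{proof}[Proof of Theorem \ref{thm:C}]
Lemma \ref{lem:list} applies to $S$. By Akizuki--Nakano vanishing on the orbifold $\cS$, the bundle $\Omega$ contains no ample line bundle. So $K$ is not ample, by Theorem \ref{thm:main}.

Suppose that $K\equiv0$. Its order $u$ in $\Cl(S)$ is prime to $6$, and $u>1$ because $p_g(Y)=0$. The canonical cover has trivial canonical class and Du Val singularities, among them $A_1$ points. Its minimal resolution is thus a K3 surface. Let $w_i$ be the Euler characteristic of the preimage of $P_i$ in that surface. Then
\[
24=-u+w_1+w_2+w_3+w_4 .
\]
If $P_i$ is cyclic of order $r_i$ and $K$ has order $u_i$ there, then $w_i=(u/u_i)(r_i/u_i)$. If $P_i$ is icosahedral, then $w_i\ge9$.

If $r_2=3$, the equation reads $24=4u+w_3+w_4$. So $u=5$ and $w_3+w_4=4$. This is impossible, since each of $w_3,w_4$ is either $1$ or at least $5$. For the orders $(2,5,5,r_4)$, it reads $24=u+w_2+w_3+w_4$. Then $u\le21$ is prime, and each of $w_2,w_3,w_4$ is either $1$ or at least $25$. This gives $u=21$, which is again impossible.

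Hence $-K$ is ample. Then $Y$ is rational, so $T=T_1$. If $P_4$ is of type $E_8$, then $|\Lambda|=30$, so $T=0$ and the theorem of Hwang and Keum applies.

Otherwise every $\Lambda_i$ is nonzero. The map $\Cl(S)\to\Lambda_i$ is then nonzero, for otherwise $\Lambda_i$ would lie in the isotropic group $T_1$ by Lemma \ref{lem:lattice}. So at most a fifth of the classes in $H+T$ are trivial at $P_i$. Hence some class $B$ of degree one is nontrivial at all four points.

By Kawamata--Viehweg vanishing, the proof of Lemma \ref{lem:form} gives a nonzero section of $\Omega(B)$. It defines a foliation $\mathcal F$ whose tangent sheaf has degree at least $\deg(-K)-1$. This is positive because $\deg K$ is even. By \cite{BM16}, the leaves of a foliation with ample tangent sheaf are rational curves, so they form a pencil.

Let $C$ be a general leaf, with $h\ge1$ branches through the base points. The base points are singular points of $\mathcal F$ on $\cS$. The induced twisted vector field on the orbifold normalization of $C$ therefore vanishes on these branches. So $0<T_{\mathcal F}\cdot C\le2-h$, and $h=1$.

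By Lemma \ref{lem:pencil}, the pencil has at least three multiple members, and $\sum(1-1/m_b)<2$. Its general fibre on $S^0\setminus\{x_0\}$ is $\A^1$. Thus $\pi_1(S^0)$ is the orbifold group of the base, a finite triangle group. Its abelianization has order prime to $6$, so it is $\mathfrak A_5$, and $H_1(S^0;\Z)=0$. The proof of Lemma \ref{lem:pencil} shows that $G_{x_0}$ maps onto $\mathfrak A_5$, so $x_0$ is not cyclic. The theorem of Hwang and Keum completes the proof.
\end{proof}

\subsection{Positive characteristic}

\begin{proposition}\label{prop:BS}
Let $p>0$. Suppose that $S$ is tame, that $\pi_1(S^0)=1$, and that $\Omega$ contains no ample line bundle. Then $S$ has at most three singular points.
\end{proposition}

\begin{proof}
Suppose not. Then $p\ge5$ by Corollary \ref{cor:e} and Lemma \ref{lem:list}, and Lemma \ref{lem:vanish} applies. By Theorem \ref{thm:main}, $K$ is not ample.

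If $K\equiv0$, then $K=0$ and $H^1(\OO_S)=0$. So $Y$ is a K3 surface with $\rho(Y)=22$. Its discriminant group is $\Z_p^{2\sigma_0}$ for some $\sigma_0\ge1$ \cite{Art74}. But the exceptional curves span a sublattice of rank $21$ with determinant prime to $p$. This makes the $p$-part of the discriminant group cyclic, a contradiction.

If $-K$ is ample, then $h^2(T_{\cS})=h^0(\Omega(K))=0$ and $h^2(\OO_S)=0$. So $\cS$ lifts to $W(\Bbbk)$ together with a polarization. The lift is locally a quotient by the same groups, so $Y$ and its exceptional divisor lift too. The geometric generic fibre is a $\Q$-homology $\PP^2$ with the same local groups as $S$. By specialization \cite[Exp.~XIII]{SGA1}, its smooth locus has no nontrivial Galois \'etale cover of degree prime to $p$.

By Theorem \ref{thm:C} and the Lefschetz principle, the generic fibre is a Brieskorn quotient. Tameness then gives $p\ge7$. So its $\mathfrak A_5$-cover has degree prime to $p$, a contradiction.
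\end{proof}

The next proposition allows cyclic singularities whose order is divisible by $p$.

\begin{proposition}\label{prop:235}
Let $p>0$ and $\pi_1(S^0)=1$. If at least four of the groups $G_x$ are nontrivial, then exactly four are, and three of them are $\Z_2$, $\Z_3$ and $\Z_5$. In particular $p\ge7$.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:e} and Lemma \ref{lem:list}, we only have to exclude cyclic groups of orders $(2,3,11,13)$ and $(2,3,7,n)$ with $11\le n\le41$. In these cases $p\ge5$ and
\[
\eta:=\frac3{4\gamma}-e>0 .
\]
It suffices to verify the hypothesis of Proposition \ref{prop:descent} for this $\eta$, since its conclusion $e\ge1/\gamma$ is false.

Let $(X,B)$ be a final model with $\varepsilon(X,B)>-\eta=e-3/(4\gamma)$. By \eqref{eq:model} and \eqref{eq:eps}, we have $B=0$ and $U=S$. Moreover, every singular point $x$ of $X$ has $G_x\ne1$ and $o(x)<4|G_x|$. For a fork, $o(x)$ is at least $8$ and is divisible by both $4$ and $|G_x|$. As $|G_x|$ is odd or equal to $2$, no fork occurs. For a chain, $o(x)/|G_x|$ is a power of $p\ge5$, so it equals $1$.

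Thus $X$ is a tame $\Q$-homology $\PP^2$ with simply-connected smooth locus and the same four local groups. By Proposition \ref{prop:BS}, its stack carries an exact sequence
\[
0\longrightarrow L\longrightarrow\Omega\longrightarrow I_Z\otimes(K-L)\longrightarrow0
\]
with $L$ ample and $Z$ finite. If $Z$ were empty, Serre duality would give $\chi(\Omega)=2\chi(L)$. But $\chi(\Omega)=2\chi(\OO_X)-3$ is odd, by \eqref{eq:RR}. So $\deg Z\ge1/\gamma$, and
\[
L\cdot(K-L)\le e-1/\gamma\le-\eta .
\]
This is condition (ii) of Proposition \ref{prop:descent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:p}]
A tame singular point has $G_x\ne1$. So Proposition \ref{prop:235} gives everything except (b).

Suppose that $\cS$ lifts to $W_2(\Bbbk)$. By Deligne and Illusie \cite{DI87}, the truncation $\tau_{\le1}F_*\Omega^\bullet$ is then isomorphic to $\OO\oplus\Omega[-1]$. Their proof applies to Deligne--Mumford stacks \cite[\S1]{Sat12}. For $L$ ample, it follows that $h^1(-L)+h^0(\Omega(-L))$ does not decrease when $L$ is replaced by $pL$. This number vanishes for large multiples of $L$, hence for $L$ itself. Proposition \ref{prop:BS} now gives (b).
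\end{proof}

\section{Proof of Theorem \ref{thm:wild}}\label{sec:wild}

The example is the quotient of a weighted projective plane by a foliation of Jouanolou type \cite{Jou79}. Put
\[
a=p^2+p+1,\qquad b=2p^2+p+1,\qquad c=2p^2+2p+1 .
\]
These numbers are congruent to $1$ modulo $p$. They are pairwise coprime, because $b-a=p^2$, $c-b=p$ and $2a-c=1$. Let $P=\PP(a,b,c)$, with coordinates $x,y,z$. The smooth locus of $P$ is simply-connected, since the group of the standard cover $\PP^2\to P$ is generated by the inertia groups of the coordinate lines.

The vector field
\[
v=y^p\partial_x+z^p\partial_y+x^{2p}\partial_z
\]
is homogeneous of degree $d=2p^3-1$. It kills its own coefficients, so $v^p=0$. It therefore defines a $p$-closed foliation $\mathcal F$ on the stack of $P$. Let $S=P/\mathcal F$. The map $P\to S$ is a universal homeomorphism, so $S$ is a $\Q$-homology $\PP^2$.

The Euler field is $x\partial_x+y\partial_y+z\partial_z$. Hence $\mathcal F$ is singular exactly where $(y^p,z^p,x^{2p})$ is a multiple of $(x,y,z)$. At such a point, the vanishing of one coordinate forces the vanishing of all three. So $\mathcal F$ is nonsingular along $xyz=0$, and the quotient of each smooth chart is smooth there. Along this locus, $S$ has exactly three singular points, cyclic of orders $a$, $b$ and $c$.

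On the torus, put
\[
w_1=x/y^p,\qquad w_2=y/z^p,\qquad w_3=z/x^{2p}.
\]
These monomials have degree $-d$, and their exponent vectors span a sublattice of index $d$ in $\Z^3$. They therefore generate all monomials of degree divisible by $d$. Thus $(w_1:w_2:w_3)$ identifies the torus of $P$ with that of $\PP^2$. As $v(w_i)=1$ for each $i$, the foliation becomes the pencil of lines through $(1:1:1)$. It has a single singular point, where it is generated by the radial vector field. The quotient is of type $\frac1p(1,1)$ at that point and is smooth elsewhere on the torus.

Let $u$ be the parameter of this pencil, and write $\Bbbk(P)=\Bbbk(u,w)$. Then $\Bbbk(S)=\Bbbk(u,w^p)$, so $S$ is rational. The locus $S^0$ is universally homeomorphic to $P^0$ minus a point, so it is simply-connected. Hence $T=T_1$ is a $p$-group. Since $t^2$ divides $|\Lambda|=pabc$, we get $T=0$ and $\Cl(S)\cong\Z$.

Finally, let $S$ be any surface as in the last sentence of the theorem. By Lemma \ref{lem:lattice}, the orders of its singular points are pairwise coprime. So at most one of them is a power of $p$, and all the other singular points have $G_x\ne1$. Proposition \ref{prop:235} gives the stated bounds. \qed

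\end{document}
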